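\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\def\Q{\mathbf{Q}}\def\R{\mathbf{R}}\def\C{\mathbf{C}}\def\A{\mathbf{A}}
\def\GL{\mathrm{GL}}\def\Sp{\mathrm{Sp}}\def\U{\mathrm{U}}
\def\Sh{\mathrm{Sh}}\def\Hom{\mathrm{Hom}}\def\Sym{\mathrm{Sym}}
\def\Ind{\mathrm{Ind}}\def\pr{\mathrm{pr}}
\def\g{\mathfrak{g}}\def\p{\mathfrak{p}}
\def\cP{\mathcal{P}}\def\cS{\mathcal{S}}\def\cJ{\mathcal{J}}\def\cM{\mathcal{M}}

\title{Siegel cycles and endoscopic lifts from $\U_{n+1}\times\U_n$ to $\U_{2n+1}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

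\begin{document}

\begin{abstract}
We prove new cases of the conjectures of Tate and Hodge in the tempered middle cohomology of Shimura varieties of arbitrarily large real rank. A unitary Shimura variety of signature $(n+1,n)$ contains Siegel modular varieties of genus $n$, which have half its dimension. Let $\pi$ be a generic cohomological cuspidal representation that is an endoscopic lift from $\U_{n+1}\times\U_n$ with interlacing weights. We show that the cohomology classes attached to $\pi$ are linear combinations of these Siegel cycles. This holds for every $n$, every CM field and every weight. No non-vanishing of an $L$-value or of an archimedean integral is assumed.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

When a parameter of a unitary group splits as a direct sum, the determinant of a summand can appear as a line in the cohomology of the Shimura variety. This article finds the algebraic cycles behind an infinite family of such lines.

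\subsection{Motivation}

Tate's conjecture predicts that a functorial lift from a suitable smaller group is accompanied by an algebraic cycle. Harder, Langlands and Rapoport \cite{HLR} confirmed this for base change on Hilbert modular surfaces, and Blasius and Rogawski \cite{BR} for endoscopy on Picard modular surfaces. Cauchi, Lemma and Rodrigues Jacinto \cite{CLR} treat lifts from $G_2$ on Siegel sixfolds. They relate the class of a Hilbert modular threefold to a pole of the Spin $L$-function, and they conclude under the hypothesis that an archimedean integral is non-zero on a cohomological vector.

One would like such theorems without hypotheses and in unbounded rank. The results of \cite{BMM} and \cite{Qiu} concern degrees away from the middle one, where the representations are non-tempered. In the middle degree, Getz and Hahn \cite{GH} treat Hilbert modular varieties. Leslie, Xiao and Zhang \cite{LXZ} study the periods that correspond to parameters of symplectic type, where a central $L$-value intervenes. Ichino and Prasanna \cite{IP} construct Hodge classes that are not known to be algebraic.

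Endoscopy is the simplest source of Tate classes. By Kottwitz's conjectural formula, the Galois representation attached to $\pi$ in the cohomology of a Shimura variety of signature $(p,q)$ is, up to duality and twist, a summand of $\bigwedge^q r_\Pi$. Here $\Pi$ is the base change of $\pi$ to $\GL_{p+q}$. If $\Pi=\rho\boxplus\rho'$ with $\rho$ of degree $q$, then
\begin{equation}\label{eq:line}
\det r_\rho\ \subset\ \textstyle\bigwedge^q(r_\rho\oplus r_{\rho'}),
\end{equation}
and this line consists of Tate classes whenever $\det r_\rho$ has finite order. To our knowledge no cycle had been attached to it for a general cuspidal $\rho$ of degree at least three. Kottwitz's formula serves only as motivation and is not used below.

\subsection{Main results}

Let $E/F$ be a CM extension of a totally real field and let $n\ge1$. Consider
\[
H=\Sp_{2n}\ \subset\ G'=\U_{2n}\ \subset\ G=\U_{2n+1},
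\]
where the unitary groups are quasi-split. The Shimura variety $\Sh(U)$ of $G$ at level $U$ has dimension $d=[F:\Q]\,n(n+1)$. The group $H$ defines Hilbert--Siegel subvarieties of dimension $d/2$.

Let $M=M^\lambda$ be the irreducible algebraic representation of $G(F\otimes\R)$ of highest weight $\lambda=(\lambda_{v,1}\ge\dots\ge\lambda_{v,2n+1})_{v\mid\infty}$, and let $\cM$ be its local system. Put $a_{v,i}=\lambda_{v,i}+n+1-i$. The space $M^H$ is a line. Hence each Hilbert--Siegel subvariety has a class in $H^d(\Sh(U),\cM)$, well defined up to a scalar. We call these classes \emph{Siegel cycles} and write $\cS(U,M)$ for their complex span. For $\lambda=0$ they are ordinary classes of algebraic cycles.

A cuspidal automorphic representation $\pi$ of $G(\A)$ has \emph{weight} $\lambda$ if $\pi_\infty$ is a discrete series with the infinitesimal character of $M$. It then defines a subspace $H^d(\pi)^U\simeq\pi_f^U$ of $H^d(\Sh(U),\cM^\vee)$.

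\begin{definition}\label{def:summand}
An \emph{interlacing summand} of $\pi$ is an isobaric sum $\rho=\rho_1\boxplus\dots\boxplus\rho_k$ on $\GL_n(\A_E)$ of pairwise non-isomorphic tempered cuspidal representations $\rho_i$ of $\GL_{n_i}(\A_E)$ such that:
\begin{enumerate}
\item each $\rho_i$ has central character trivial on $\A^\times$ and a non-zero period over $\GL_{n_i}(\A)$;
\item each $L^S(s,\pi^\vee\times\rho_i)$ has a pole at $s=1$;
\item for $v\mid\infty$, the representation $\rho_v$ is induced from the characters $(z/\bar z)^{a_{v,2i}}$, $1\le i\le n$.
\end{enumerate}
\end{definition}

For globally generic $\pi$, this says that $\rho$ is a summand of the base change of $\pi$ carrying every second archimedean exponent. Condition (1) and the temperedness of $\pi$ and $\rho$ are then automatic, by \cite{KK,Sou}, \cite{Fl,FZ} and \cite{Car}. We use only the definition as stated.

\begin{theorem}[Theorem \ref{thm:main}]\label{thm:intro}
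Let $\pi$ be a tempered, globally generic cuspidal representation of $G(\A)$ of weight $\lambda$ that has an interlacing summand. Let $U$ be neat.
\begin{enumerate}
\item Every non-zero class in $H^d(\pi)^U$ has a non-zero integral over some Siegel cycle.
\item There is a cuspidal representation $\pi'\simeq\pi$ such that
\[
\cS(U,M^\vee)\cap H^d(\Sh(U),\cM^\vee)[\pi_f]=H^d(\pi')^U .
\]
\end{enumerate}
\end{theorem}

Mok's classification \cite{Mok} gives multiplicity one, so in fact $\pi'=\pi$. Thus for $\lambda=0$ the class of every harmonic form attached to $\pi$ is a complex combination of algebraic cycles. These classes are the ones predicted by \eqref{eq:line}. The proof of Theorem \ref{thm:intro} does not use \cite{Mok}, but the following consequence does.

\begin{corollary}[Corollary \ref{cor:tate}]\label{cor:intro}
Assume in addition that $\sum_ia_{v,2i}=0$ for every $v\mid\infty$, and that no other family of $n$-element subsets $I_v\subset\{1,\dots,2n+1\}$ satisfies $\sum_v\sum_{i\in I_v}a_{v,i}=0$. Then Siegel cycles span all classes of type $(d/2,d/2)$ in the $\pi_f$-isotypic cohomology. They also span all Tate classes in it that are defined over some number field, for every prime $\ell$.
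\end{corollary}

The second assumption excludes finitely many hyperplanes in the space of weights that satisfy the first.

\begin{example}
Let $F=\Q$. Let $f$ and $g$ be newforms of weight $3$ without complex multiplication, whose character is the quadratic character $\eta$ of $E$. By \cite{NT}, the representations $\Sym^nf_E$ and $\rho=\Sym^{n-1}g_E$ are cuspidal. The Asai representation of a base change is $\Sym^2\oplus(\bigwedge^2\otimes\eta)$, so both Asai $L$-functions have a pole at $s=1$. Descent \cite{GRS} and \cite{KK} give a generic cuspidal $\pi$ of weight $0$ with base change $\Sym^nf_E\boxplus\rho$. The exponents $n,n-2,\dots,-n$ and $n-1,\dots,1-n$ interlace. So Theorem \ref{thm:intro} applies with constant coefficients for every $n$.
\end{example}

Genericity plays the role that the existence of a Fourier coefficient plays in \cite{CLR}. It cannot be removed: Siegel cycles are orthogonal to every cuspidal representation that is not globally generic (Corollary \ref{cor:generic}). The counterpart of the archimedean hypothesis of \cite{CLR} is proved here in every weight (Theorem \ref{thm:arch}).

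\begin{remark}
We do not prove the Tate conjecture for the whole variety $\Sh(U)$. If the exponents of $\rho$ and $\rho'$ do not interlace, the line \eqref{eq:line} should belong to a non-generic discrete series, which Siegel cycles do not see. We also do not prove that a non-zero Siegel cycle forces $\pi$ to be endoscopic, and we make no new claim about lifts from $G_2$.
\end{remark}

\subsection{Overview of the proofs}

The pairing with a Siegel cycle is a period over $H$, evaluated at a prescribed archimedean vector $u$. This period is not an Euler product. We restrict $\pi$ to $G'$ and isolate one spectral component, a residual representation $\cJ$ built from $\rho$. A Rankin--Selberg integral shows that $\pi$ projects non-trivially to $\cJ$. The $H$-period is continuous for the $L^2$ Sobolev topology of $G'$. This lets us compute it on $\cJ$ and separate $\cJ$ from the rest of the spectrum.

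The main difficulty is to show that $u$ survives the projection. The component of $\cJ$ at infinity is a non-tempered quotient of $\pi_\infty$, so it does not occur in the unitary restriction of $\pi_\infty$. We construct the quotient map on an auxiliary compact Shimura variety. There the relevant cycle is non-zero for a topological reason: its self-intersection is $2^{-n}$ times its Euler characteristic. Multiplicity one carries the conclusion back to $\pi$.

Several ingredients are due to others. The Rankin--Selberg integral is that of Gelbart and Piatetski-Shapiro, Tamir \cite{Tam}, and Ben-Artzi and Soudry \cite{BAS}. For $n=1$ the link between periods and endoscopy is in \cite{GeRS}. Our orbit analysis follows \cite{JR,LO}, and the period for $\Sp_{2n}\subset\GL_{2n+1}$ is studied for Eisenstein series in \cite{LX}. Euler classes are used to detect geodesic cycles in \cite{BC}, and translation functors are used for archimedean non-vanishing in \cite{DX}. Our contribution is the statement about cycles, together with the archimedean theorem on which it rests.

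\subsection{Structure of the manuscript}

Section \ref{sec:prelim} sets up notation and recalls cohomological representations. Section \ref{sec:cycles} defines the cycles and expresses the pairing as a period. Section \ref{sec:arch} proves the archimedean theorem. Sections \ref{sec:RS} and \ref{sec:periods} treat the two steps $G\supset G'$ and $G'\supset H$. Section \ref{sec:final} combines them.

\section{Preliminaries}\label{sec:prelim}

\subsection{Algebraic groups}

We write $\A$ for the adeles of $F$ and $[X]=X(F)\backslash X(\A)$. Induction is normalized, and $|\cdot|$ is the absolute value of $E$ unless another field is indicated. Representations of real groups are taken in their Casselman--Wallach form, and maps between them are continuous.

Let $W$ be a symplectic space over $F$ with symplectic basis $e_1,\dots,e_n,f_1,\dots,f_n$. Its form extends to a skew-Hermitian form $\langle\,,\rangle$ on $V'=W\otimes_FE$. Let $V$ be the orthogonal sum of $V'$ and a non-degenerate line $Ee_0$. We put $H=\Sp(W)$, $G'=\U(V')$ and $G=\U(V)$. Conjugation on $V'$ induces an involution $\theta$ of $G'$ with fixed group $H$.

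The flag defined by $e_1,\dots,e_n$ gives Borel subgroups $B_H\subset B'\subset B$. Let $P=\GL_{n/E}\ltimes N\subset G'$ be the stabilizer of $\langle e_1,\dots,e_n\rangle$. For a diagonal element $t=(t_1,\dots,t_n)$ of $\GL_n$ we have
\begin{equation}\label{eq:mod}
\delta_{B'}(t)=\prod_i|t_i|^{2(n-i)+1},\qquad \delta_B(t)=\delta_{B'}(t)\,|\det t|,\qquad \delta_{B_H}(t)=\delta_{B'}(t)^{1/2}|\det t|^{1/2},
\end{equation}
the last formula being for $t\in H$.

\subsection{Real groups and branching laws}

Fix a real place of $F$. Embed $E$ in $\C$ so that $e_0$ is positive for the Hermitian form $i^{-1}\langle\,,\rangle$. The vectors $e_j-if_j$ and $e_0$ span a positive space $V_+$, and the vectors $e_j+if_j$ span its negative complement $V_-$. In these bases the maximal compact subgroups are
\[
K=\U(n+1)\times\U(n),\qquad K'=\U(n)\times\U(n),\qquad K_H=\{(k,\bar k):k\in\U(n)\}.
\]
A diagonal element $t\in\GL_n(\C)\subset P$ with unitary entries is the element $(t,t)$ of $K'$. Let $\p_H\subset\p'\subset\p$ be the complexified Cartan complements. When we work at a single place we write $d=n(n+1)=\dim\p_H$. We fix a generator $X_0$ of $\bigwedge^d\p_H$.

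The restriction of $M^\lambda$ to $G'$ is the multiplicity-free sum of the representations whose highest weight $\mu$ interlaces $\lambda$. Such a representation has an $H$-fixed vector exactly when $\mu_{2i-1}=\mu_{2i}$ for all $i$, and the fixed space is then a line. Hence $(M^\lambda)^H$ is a line $\C m^\lambda$. It lies in the $G'$-summand $M'^\lambda$ of highest weight
\[
\mu=(\lambda_2,\lambda_2,\lambda_4,\lambda_4,\dots,\lambda_{2n},\lambda_{2n}).
\]
The Cartan product $M^\lambda\otimes M^\nu\to M^{\lambda+\nu}$ is multiplication of sections on the flag variety, so it kills no non-zero pure tensor. Therefore
\begin{equation}\label{eq:cartan}
m^\lambda\cdot m^\nu\in\C^\times m^{\lambda+\nu}.
\end{equation}

\subsection{Cohomological representations}\label{ss:VZ}

We stay at one real place and recall what we need from \cite{VZ} and \cite[II.5]{BW}.

The discrete series of $G$ with the infinitesimal character of $M^\lambda$ are indexed by the $n$-element subsets $I\subset\{1,\dots,2n+1\}$. The set $I$ records which $a_i$ belong to the factor $\U(n)$ of $K$. For such a representation $\pi_I$, the space
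\[
H^d(\g,K;\pi_I\otimes M^{\lambda\vee})=\Hom_K(\textstyle\bigwedge^d\p\otimes M^\lambda,\pi_I)
\]
is a line. A generator $\omega_I$ takes values in the minimal $K$-type, whose highest weight has entries
\begin{equation}\label{eq:Ktype}
t_i=\begin{cases}\lambda_i+n-2\,\#\{j\in I:j<i\},&i\notin I,\\ \lambda_i+n+1-2\,\#\{j\notin I:j<i\},&i\in I.\end{cases}
\end{equation}
If $\lambda$ is strictly decreasing, no other irreducible unitary representation has cohomology with these coefficients. For any $\lambda$, exactly one irreducible unitary representation with such cohomology is generic, namely $\pi_I$ for $I=\{2,4,\dots,2n\}$. We denote it by $\pi^\lambda$ and its cocycle by $\omega^\lambda$. The \emph{test vector} is
\[
u^\lambda=\omega^\lambda(X_0\otimes m^\lambda)\in\pi^\lambda .
\]

Let $A^\lambda$ be the representation $A_{\mathfrak q}(\mu)$ of $G'$ with Levi subgroup $\U(1,1)^n$. It has the following properties.
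\begin{itemize}
\item[(A1)] Its minimal $K'$-type is $\tau\boxtimes\tau$, where $\tau$ has highest weight $(a_2,a_4,\dots,a_{2n})$. Every $K'$-map $\bigwedge^\bullet\p'\otimes M'^\lambda\to A^\lambda$ takes values in this $K'$-type.
\item[(A2)] It is the Langlands quotient of $\Ind_P^{G'}(\rho^\lambda|\det|^{1/2})$, where $\rho^\lambda$ is induced from the characters $(z/\bar z)^{a_{2i}}$ \cite[Theorem 6.16]{VZ}.
\item[(A3)] If $\lambda$ is strictly decreasing, it is the only irreducible unitary $\sigma$ with $H^d(\g',K';\sigma\otimes M'^{\lambda\vee})\ne0$.
\end{itemize}
To see (A3), note that the Levi subgroup attached to $\sigma$ centralizes $\mu$, so its blocks have size at most two. If $r$ of the blocks are $\U(1,1)$, the top cohomological degree is $n^2+r$. Degree $d=n^2+n$ forces $r=n$.

\subsection{Cohomology of the Shimura variety}

Let $h$ be the homomorphism for which $z\in\C^\times$ acts trivially on $V_+$ and by $z/\bar z$ on $V_-$ at every real place. It defines a Shimura datum with domain $D$ and varieties $\Sh(U)$. By \cite{Fr,FS}, $H^\bullet(\Sh(U),\cM)$ is the Hecke-equivariant direct sum of its cuspidal and Eisenstein parts.

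\begin{lemma}\label{lem:cusp}
No tempered system of unramified Hecke eigenvalues occurs in the Eisenstein part.
\end{lemma}

\begin{proof}
A system in the Eisenstein part comes from a representation induced from a cuspidal representation of a proper Levi subgroup, with the infinitesimal character of $M^\vee$. Let $\sigma$ be a factor on some $\GL_r(\A_E)$. At a complex place its infinitesimal character is $(\{b_j\},\{-b'_j\})$ for $2r$ distinct integers $b_j,b'_j$. If $\sigma$ were unitary, its complex conjugate would be its dual, and this would give $\{b_j\}=\{b'_j\}$. So the central character of $\sigma$ is not unitary. Hence at every unramified place some Satake eigenvalue has absolute value different from $1$.
\end{proof}

\section{Construction of the cycle classes}\label{sec:cycles}

Let $Z'$ be the centre of $G'$. The homomorphism $h$ factors through $HZ'$. So the symmetric domain $Y$ of $H$, a product of Siegel half-spaces, is a complex submanifold of $D$ attached to a Shimura subdatum. For $g\in G(\A_f)$ put $\Gamma_g=H(F)\cap gUg^{-1}$. The map
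\[
\Gamma_g\backslash Y\longrightarrow\Sh(U),\qquad y\longmapsto[y,g],
\]
is a finite morphism of algebraic varieties. The vector $m=\bigotimes_vm^{\lambda_v}$ is a flat section of the pull-back of $\cM$.

\begin{definition}
The Siegel cycle $\mathcal Z_g\in H^d(\Sh(U),\cM)$ is the Gysin image of $m$. The span of all the $\mathcal Z_g$ is $\cS(U,M)$.
\end{definition}

This span is stable under the Hecke algebra. For a function $\varphi$ on $[G]$ or on $[G']$, write
\[
\cP(\varphi)=\int_{[H]}\varphi(x)\,dx .
\]
Let $\pi$ be cuspidal with $\pi_\infty=\bigotimes_v\pi^{\lambda_v}$. Put $\omega=\bigotimes_v\omega^{\lambda_v}$ and $u=\bigotimes_vu^{\lambda_v}$. For $\varphi_f\in\pi_f^U$, the harmonic form $\omega\otimes\varphi_f$ is rapidly decreasing, so it defines a compactly supported class \cite[\S5]{Bor}.

\begin{proposition}\label{prop:pairing}
There is a constant $c_g\ne0$ such that
\[
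\langle\mathcal Z_g,\omega\otimes\varphi_f\rangle=c_g\,\cP(u\otimes g\varphi_f).
\]
The same formula holds for any cuspidal harmonic form of degree $d$, with $u$ replaced by the value of its cocycle on $X_0\otimes m$.
\end{proposition}

\begin{proof}
By \cite[\S5]{Bor}, the pairing is the integral over $\Gamma_g\backslash Y$ of the form contracted with $m$. Evaluating on $X_0$ turns this into the integral of $u\otimes g\varphi_f$ over $\Gamma_g\backslash H(F\otimes\R)$. By strong approximation, that quotient is $[H]/(H(\A_f)\cap gUg^{-1})$.
\end{proof}

\section{Non-vanishing on the test vector}\label{sec:arch}

In this section $H\subset G'\subset G$ denote the real groups $\Sp_{2n}(\R)\subset\U(n,n)\subset\U(n+1,n)$.

\begin{theorem}\label{thm:arch}
For every $\lambda$, the space $\Hom_{G'}(\pi^\lambda,A^\lambda)$ is a line. A generator $T$ sends $u^\lambda$ to a non-zero $K_H$-fixed vector in the minimal $K'$-type of $A^\lambda$.
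\end{theorem}

The space has dimension at most one by Sun and Zhu \cite{SZ}. The vector $T(u^\lambda)$ is $K_H$-fixed, and it lies in the minimal $K'$-type by (A1). So we must construct one map $T$ with $T(u^\lambda)\ne0$.

\subsection{Two computations with $K$-types}

\begin{lemma}\label{lem:chamber}
If $\omega_I(X_0\otimes m^\lambda)\ne0$, then $I=\{2,4,\dots,2n\}$.
\end{lemma}

\begin{proof}
Write $I=\{y_1<\dots<y_n\}$, with complement $\{x_1<\dots<x_{n+1}\}$. By hypothesis the minimal $K$-type $\tau_1\boxtimes\tau_2$ has a non-zero $K_H$-fixed vector. So $\tau_2$ occurs in $\tau_1|_{\U(n)}$, which means that $t_{x_j}\ge t_{y_j}\ge t_{x_{j+1}}$ for all $j$. If $y_j<x_j$, then \eqref{eq:Ktype} gives
\[
t_{y_j}\ge\lambda_{y_j}+n+3-2j>\lambda_{x_j}+n-2j\ge t_{x_j}.
\]
If $y_j>x_{j+1}$, it gives
\[
t_{y_j}\le\lambda_{y_j}+n-1-2j<\lambda_{x_{j+1}}+n+2-2j\le t_{x_{j+1}}.
\]
Both are impossible. Hence $x_j<y_j<x_{j+1}$ for all $j$.
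\end{proof}

Realize $I^\lambda=\Ind_P^{G'}(\rho^\lambda|\det|^{1/2})$ as a representation induced from $B'$, with the characters $(z/\bar z)^{a_{2i}}$ in any order. These characters are trivial on $\R^\times$. By \eqref{eq:mod}, the restriction to $H$ of a function in $I^\lambda$ transforms under $B_H$ by $\delta_{B_H}$. So
\[
\ell^\lambda(f)=\int_{K_H}f(k)\,dk
\]
is an $H$-invariant functional on $I^\lambda$.

\begin{lemma}\label{lem:ell}
The $K'$-type $\tau\boxtimes\tau$ occurs once in $I^\lambda$. Its $K_H$-fixed vectors form a line, and $\ell^\lambda$ is non-zero on this line.
\end{lemma}

\begin{proof}
Let $b$ be the extremal weight of $\tau$ given by the chosen order. The group $B'\cap K'$ consists of the pairs $(t,t)$, and the inducing character restricts to it as $2b$. This weight occurs once in $\tau\otimes\tau$, on the line $w_b\otimes w_b$, where $w_b$ has weight $b$. Frobenius reciprocity gives the first claim. The embedding sends $w$ to the function $k\mapsto\xi(kw)$, where $\xi$ takes the coefficient of $w_b\otimes w_b$.

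The representation $k\mapsto\tau(\bar k)$ is $\tau^\vee$, and $w_b$ has weight $-b$ in it. So the $K_H$-fixed vectors are the multiples of the identity $w\in\tau\otimes\tau^\vee$. Its coefficient on $w_b\otimes w_b$ is non-zero. The value of $\ell^\lambda$ on the corresponding function is $\xi(w)\ne0$.
\end{proof}

\subsection{Regular weights}

\begin{proposition}\label{prop:regular}
Let $\lambda$ be strictly decreasing. There are $T\in\Hom_{G'}(\pi^\lambda,A^\lambda)$ and $\beta\in\Hom_H(A^\lambda,\C)$ with $\beta(Tu^\lambda)\ne0$.
\end{proposition}

\begin{proof}
\emph{Step 1: compact quotients.} Let $F_0=\Q(\sqrt2)$, $E_0=F_0(i)$ and $\varepsilon=1+\sqrt2$. On $E_0^n\oplus E_0^n\oplus E_0$ take the Hermitian form $|x|^2-\varepsilon|y|^2+|z|^2$. It has signature $(n+1,n)$ at one real place of $F_0$ and is definite at the other. Its principal congruence subgroup $\Gamma$ of level $3$ is therefore a torsion-free cocompact lattice in $G$, and $\Gamma'=\Gamma\cap G'$ is cocompact in $G'$.

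The antilinear map $(x,y)\mapsto(\varepsilon\bar y,\bar x)$ has square $\varepsilon$ and scales the form by $-\varepsilon$. Conjugation by it is an $F_0$-rational involution. It preserves $\Gamma'$ because $\varepsilon$ is a unit, and at the indefinite place it can be identified with $\theta$. So $\Gamma_H=\Gamma\cap H$ is cocompact in $H$. We obtain compact complex manifolds
\[
Z=\Gamma_H\backslash H/K_H\longrightarrow X'=\Gamma'\backslash G'/K'\longrightarrow X=\Gamma\backslash G/K .
\]
Both maps are embeddings. Indeed, suppose that $\gamma\in\Gamma'$ carries one $\theta$-fixed point to another. Then $\theta(\gamma)^{-1}\gamma$ has a fixed point, so it is trivial and $\gamma\in\Gamma_H$. For the second map use conjugation by $\mathrm{diag}(1,\dots,1,-1)$ in the same way. Its centralizer in $\Gamma$ is $\Gamma'$, because a root of unity congruent to $1$ modulo $3$ is trivial.

\emph{Step 2: the self-intersection.} Let $S$ be the homogeneous bundle of rank $n$ on $Z$ attached to $V_-^\vee$. Then
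\[
TZ=\Sym^2S,\qquad TX|_Z=S\otimes(S\oplus\mathcal O),\qquad N_{Z/X}=\textstyle\bigwedge^2S\oplus S .
\]
In terms of the Chern roots $s_i$ of $S$,
\[
c_{\rm top}(N_{Z/X})=\prod_{i<j}(s_i+s_j)\prod_is_i=2^{-n}c_{\rm top}(TZ).
\]
Choose an $H$-fixed vector $m^\vee\in M^{\lambda\vee}$ with $\langle m^\vee,m^\lambda\rangle=1$, and let $\eta\in H^d(X,\cM^\vee)$ be its Gysin image. Then
\[
\int_Z\langle\eta,m^\lambda\rangle=2^{-n}\chi(Z),
\]
and this is non-zero by Hirzebruch proportionality.

\emph{Step 3: spectral decomposition.} By Matsushima's formula and \S\ref{ss:VZ}, the class $\eta$ is a finite sum of forms $\iota\circ\omega_I$ for embeddings $\iota:\pi_I\to C^\infty(\Gamma\backslash G)$. One of these forms has non-zero integral over $Z$. By Lemma \ref{lem:chamber}, the corresponding $\pi_I$ is $\pi^\lambda$.

Restrict this form to $X'$, and restrict its coefficients to $M'^\lambda$. Write $L^2(\Gamma'\backslash G')$ as a Hilbert sum of irreducible representations $\sigma$. Let $T_\sigma:\pi^\lambda\to\sigma$ be the map $\iota$, followed by restriction and orthogonal projection. By Matsushima's formula for $X'$, the restricted class is the finite sum of the classes of the cocycles $T_\sigma\circ\omega^\lambda$. One of these classes has non-zero integral over $Z$. By (A3), the corresponding $\sigma$ is isomorphic to $A^\lambda$. Take $T=T_\sigma$, and let $\beta$ be integration over $\Gamma_H\backslash H$.
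\end{proof}

\subsection{Arbitrary weights}

\begin{proof}[Proof of Theorem \ref{thm:arch}]
Choose a strictly decreasing weight $\nu$. Apply Proposition \ref{prop:regular} to $\lambda+\nu$, obtaining $T^+$ and $\beta^+$. Let $j:M^\lambda\to M^{\lambda+\nu}\otimes M^{\nu\vee}$ be adjoint to the Cartan product, and let $p:M^{\nu\vee}\to M'^{\nu\vee}$ be restriction. Put
\[
c=(\omega^{\lambda+\nu}\otimes1)\circ j,\qquad\widetilde T=T^+\otimes p,\qquad\widetilde\beta=\beta^+\otimes m^\nu .
\]
Here $c$ is a $(\g,K)$-cocycle with values in $\Hom(M^\lambda,\pi^{\lambda+\nu}\otimes M^{\nu\vee})$. The map $\widetilde T$ is $G'$-equivariant with target $A^{\lambda+\nu}\otimes M'^{\nu\vee}$, and $\widetilde\beta$ is an $H$-invariant functional on that target. By \eqref{eq:cartan},
\begin{equation}\label{eq:transl}
\widetilde\beta\,\widetilde T\,c(X_0\otimes m^\lambda)=\beta^+T^+\omega^{\lambda+\nu}(X_0\otimes m^\lambda\cdot m^\nu)\ne0 .
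\end{equation}
The complex computing $H^\bullet(\mathfrak h,K_H;\C)$ has zero differential. So the left side of \eqref{eq:transl} depends only on the $(\g',K')$-cohomology class of $\widetilde Tc$ restricted to $M'^\lambda$.

Decompose both tensor products by generalized infinitesimal character. By Wigner's lemma, only the summands with the infinitesimal characters of $M^\lambda$ and of $M'^\lambda$ contribute to cohomology. By the translation principle \cite[Chapter VII]{KV}, these summands are $\pi^\lambda$ and $A^\lambda$. In \eqref{eq:transl} we may therefore replace $c$ by its component in $\pi^\lambda$, which is a multiple of $\omega^\lambda$. We may also replace $\widetilde T$ by its component $T:\pi^\lambda\to A^\lambda$. It follows that $T(u^\lambda)\ne0$.
\end{proof}

\section{Integral representation and residue}\label{sec:RS}

We return to the global setting. From now on, $\pi$ and $\rho$ are as in Theorem \ref{thm:intro}.

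\subsection{Eisenstein series}

Let $Q\subset P$ be the standard parabolic subgroup of $G'$ with Levi subgroup $\prod_i\GL_{n_i/E}$. For $\underline s\in\C^k$, let $E(f,\underline s)$ be the Eisenstein series induced from $\bigotimes_i\rho_i|\det|^{s_i}$. On the diagonal $s_1=\dots=s_k=s$, the induced representation is
\[
I(s)=\Ind_P^{G'}(\rho|\det|^s).
\]
Each $\rho_v$ is irreducible and tempered. So $I(1/2)$ has a unique irreducible quotient $J$, and $\Hom(J,I(-1/2))$ is a line. By (A2), $J_v=A^{\lambda_v}$ for $v\mid\infty$.

\begin{lemma}[cf.\ {\cite[Theorem 2.1]{GRS}}]\label{lem:residue}
The function $\prod_i(s_i-\frac12)\,E(f,\underline s)$ is holomorphic at $(\frac12,\dots,\frac12)$. Its value $R(f)$ there is square-integrable. The cuspidal components of $R(f)$ belong to representations induced from the $\rho_i|\det|^{-1/2}$, taken in some order.
\end{lemma}

\begin{proof}
It suffices to examine the intertwining operators in the cuspidal constant terms \cite[IV.1]{MW}. These factor into operators of rank one. The $\rho_i$ are distinguished, hence conjugate self-dual, and they are distinct. So the operators attached to $s_i\pm s_j$ are holomorphic at our point. The operator attached to $2s_i$ has at most a simple pole. Only the Weyl elements that change every sign can therefore contribute to $R(f)$. They give the exponent $(-\frac12,\dots,-\frac12)$, and Langlands' criterion \cite[I.4.11]{MW} applies.
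\end{proof}

\subsection{Fourier coefficients}

Let $\widetilde N$ be the unipotent radical of the stabilizer of $\langle e_1,\dots,e_n\rangle$ in $G$. It contains $N$, and $\widetilde N/N\simeq E^n$. Thus $(\GL_n\ltimes\widetilde N)/N$ is the mirabolic subgroup of $\GL_{n+1/E}$. Let $\varphi$ be any cusp form on $G$, and let $\varphi_N$ be its integral over $[N]$. Then $\varphi_N$ is cuspidal on this mirabolic subgroup. The expansion of Piatetski-Shapiro and Shalika gives
\begin{equation}\label{eq:fourier}
\varphi_N(g)=\sum_{\gamma\in N_n(E)\backslash\GL_n(E)}W_\varphi(\gamma g).
\end{equation}
Here $N_n$ is the upper unitriangular group, and $W_\varphi$ is the Whittaker function of $\varphi$ for a generic character $\psi$.

\subsection{The residue of the integral}

\begin{proposition}\label{prop:RS}
There are $\varphi\in\pi$ and $f$ such that $\int_{[G']}\overline{\varphi(g)}\,R(f)(g)\,dg\ne0$.
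\end{proposition}

\begin{proof}
Let $Z(s)$ be the integral of $\bar\varphi$ against $E(f,(s,\dots,s))$ over $[G']$. The integral in the statement is the value of $(s-\frac12)^kZ(s)$ at $s=\frac12$.

By induction in stages, $E(f,(s,\dots,s))$ is the Eisenstein series for $P$ attached to $\rho$, where $\rho$ is realized by unitary Eisenstein series on $\GL_n$. This realization is globally generic because the $\rho_i$ are distinct. Let $W_{f,s}$ be the section obtained by applying its Whittaker functional. For large $\mathrm{Re}(s)$, unfolding and \eqref{eq:fourier} give
\[
Z(s)=\int_{N_n(\A_E)N(\A)\backslash G'(\A)}\overline{W_\varphi(g)}\,W_{f,s}(g)\,dg .
\]
For factorizable data and large $S$, the unramified computation of \cite{Tam,BAS} gives
\begin{equation}\label{eq:euler}
Z(s)=\frac{\prod_iL^S(s+\frac12,\pi^\vee\times\rho_i)}{L^S(2s+1,\rho,\mathrm{As})}\ \prod_{v\in S}Z_v(s).
\end{equation}
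At $s=\frac12$ the numerator has a pole of order at least $k$, and the denominator is an absolutely convergent Euler product. It remains to show that each $Z_v$ is holomorphic up to $s=\frac12$ and can be made non-zero there.

On the torus, a tempered Whittaker function is bounded by the square root of the modulus character, times a polynomial in the logarithm, times a factor that decays rapidly when some simple root is large \cite[\S15.2]{Wal}, \cite{LM}. These bounds are continuous in the vector. By \eqref{eq:mod} and the Iwasawa decomposition, the integrand of $Z_v$ is bounded by $|\det t|^{\mathrm{Re}(s)+1/2}$ times such factors. The character $\det t$ is a product of positive powers of the simple roots $t_i/t_{i+1}$ and $t_n$ of $G$. So $Z_v$ converges and is holomorphic for $\mathrm{Re}(s)>-\frac12$, and it is continuous in the data.

Suppose that $Z_v(\frac12)$ vanishes for all data. Use sections supported on the open Bruhat cell. We find that
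\begin{equation}\label{eq:B}
\int_{N_n(E_v)\backslash\GL_n(E_v)}\overline{W^\natural(x)}\,w(x)\,|\det x|^{1/2}\,dx=0
\end{equation}
for all Whittaker functions $W$ of $\pi_v$ and $w$ of $\rho_v$, where $W^\natural=\delta_P^{-1/2}\,W|_{\GL_n}$.

Averaging $W$ over $\widetilde N$ against a test function multiplies $W^\natural(x)$ by a Schwartz function $\Phi$ of the last row of $x$. We can arrange that $\Phi$ is non-zero at any given point. By the estimates above, both $W^\natural$ and $\bar\Phi\,w\,|\det|^{1/2}$ lie in $L^2(N_n\backslash\GL_n,\psi)$. By \eqref{eq:B} they are orthogonal.

This Hilbert space is an irreducible unitary representation of the mirabolic subgroup of $\GL_{n+1}(E_v)$. The functions $W^\natural$ span a non-zero invariant subspace, which is therefore dense. Hence $\bar\Phi w=0$ for all $\Phi$ and $w$, which is absurd.
\end{proof}

\section{Symplectic periods on $\U_{2n}$}\label{sec:periods}

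\subsection{Continuity}

Let $\mathcal H^r\subset L^2([G'])$ be the Sobolev space of order $r$ for the archimedean Lie algebra.

\begin{lemma}\label{lem:sobolev}
Let $r$ be large and let $U'\subset G'(\A_f)$ be compact open. Then $\cP$ converges absolutely and is continuous on $(\mathcal H^r)^{U'}$.
\end{lemma}

\begin{proof}
Let $g$ lie in a Siegel set, with torus component $t$. The translate by $g$ of a fixed small ball maps to $[G']$ with multiplicity $O(\delta_{B'}(t))$. So Sobolev's inequality gives $|\varphi(g)|\ll\delta_{B'}(t)^{1/2}\|\varphi\|_r$. A Siegel set of $H$ is contained in one of $G'$. By \eqref{eq:mod}, the integral of $|\varphi|$ over it is bounded by a constant times
\[
\|\varphi\|_r\int_{t_i/t_{i+1}\ge c,\ t_n\ge c}\ \prod_i|t_i|^{-1/2}\,d^\times t ,
\]
and this is finite.
\end{proof}

\subsection{Calculation of orbits}

Recall the decomposition $L^2([G'])=\widehat\bigoplus_\chi L^2_\chi$ by cuspidal data \cite[II.2]{MW}. The space $L^2_\chi$ is the closed span of the pseudo-Eisenstein series
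\[
\Theta_f(g)=\sum_{\gamma\in Q_1(F)\backslash G'(F)}f(\gamma g).
\]
Here $Q_1=L_1N_1$ and a cuspidal representation of $L_1$ run over the representatives of $\chi$. The smooth function $f$ lives on $N_1(\A)L_1(F)\backslash G'(\A)$. It is of the given cuspidal type along $L_1(\A)^1$, and it is compactly supported in the direction of the split centre $A_1$. We call $\chi$ \emph{linear} if $L_1$ is a product of general linear groups.

Let $\chi_\rho$ be the datum of $\bigotimes_i\rho_i$. Its representatives are the orderings of the $\rho_i$. For $f$ attached to one of them, put
\[
\widehat f(g)=\int_{A_1}f(ag)\,\delta_{Q_1}(a)^{-1/2}|\det a|^{-1/2}\,da .
\]
The map $f\mapsto\widehat f$ is an equivariant surjection onto the representation induced from the $\rho_i|\det|^{1/2}$ in that order, which is isomorphic to $I(1/2)$. On this representation define
\[
\ell(\phi)=\int_{\mathbf K_H}\int_{L_H(F)\backslash L_H(\A)^1}\phi(xk)\,dx\,dk .
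\]
Here $L_H=L_1\cap H=\prod_i\GL_{n_i/F}$, and $\mathbf K_H$ is a standard maximal compact subgroup of $H(\A)$.

The functional $\ell$ is non-zero by Definition \ref{def:summand}(1). An irreducible representation of $\GL_r(\C)$ has at most one $\GL_r(\R)$-invariant functional up to scalars \cite{AG}. On $\rho_{i,v}$, that functional is integration over $\mathrm O(n_i)$ in the induced model. Hence
\begin{equation}\label{eq:ell}
\ell=\Big(\bigotimes_{v\mid\infty}\ell^{\lambda_v}\Big)\otimes\ell_f,\qquad\ell_f\ne0 .
\end{equation}

\begin{proposition}\label{prop:orbits}
If $\chi$ is not linear, then $\cP$ vanishes on the smooth vectors of $L^2_\chi$. If $\chi=\chi_\rho$, then $\cP(\Theta_f)=\ell(\widehat f)$.
\end{proposition}

\begin{proof}
The sum of the $|f(\gamma g)|$ is bounded \cite[II.1.10]{MW}. So we may unfold:
\[
\cP(\Theta_f)=\sum_{x\in Q_1(F)\backslash G'(F)/H(F)}\ \int_{H_x(F)\backslash H(\A)}f(xy)\,dy,\qquad H_x=H\cap x^{-1}Q_1x .
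\]
Let $Q_x=x^{-1}Q_1x$, with unipotent radical $N_x$. It is the stabilizer of a self-dual flag $\mathcal F$ in $V'$, and $\theta Q_x$ stabilizes the conjugate flag $\overline{\mathcal F}$. The group $H_x$ is the fixed group of $\theta$ in $Q_x\cap\theta Q_x$.

\emph{Case 1: $\overline{\mathcal F}$ induces a non-trivial filtration on some graded piece of $\mathcal F$.} The image of $Q_x\cap\theta Q_x$ in $Q_x/N_x$ is then a proper parabolic subgroup. Its unipotent radical is the image of $Q_x\cap\theta N_x$. If $X$ is in the Lie algebra of the latter group, then $X+\theta X$ is $\theta$-fixed and congruent to $X$ modulo $\mathrm{Lie}\,N_x$. So the $\theta$-fixed part of the unipotent radical of $Q_x\cap\theta Q_x$ maps onto this unipotent radical. The term vanishes by cuspidality.

\emph{Case 2: all the induced filtrations are trivial.} The graded spaces of $\mathcal F$ and $\overline{\mathcal F}$ are then canonically identified. So conjugation induces an antilinear involution $c$ of
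\[
\mathrm{gr}\,V'=X_1\oplus\dots\oplus X_k\oplus V_0\oplus X_k^*\oplus\dots\oplus X_1^* .
\]
It permutes the summands and satisfies $\langle cy,cz\rangle=\overline{\langle y,z\rangle}$. The group $H_x$ maps onto the centralizer of $c$ in $Q_x/N_x$, with unipotent kernel. The term therefore contains, as an inner integral, a period of a cusp form over this centralizer.

If $\chi$ is not linear, then $V_0\ne0$ and $c$ preserves $V_0$. The centralizer has the factor $\Sp(V_0^c)\subset\U(V_0)$. By Dijols and Prasad \cite{DP}, every cusp form on $\U(V_0)$ has zero period over this subgroup. So $\cP(\Theta_f)=0$ for all $f$, and Lemma \ref{lem:sobolev} gives the first assertion.

Now let $\chi=\chi_\rho$. Suppose that $cX_i$ is $X_j$ or $X_j^*$ with $j\ne i$. The period then pairs $\rho_i$ with $\rho_j$. Since both are conjugate self-dual, it vanishes unless $\rho_i\simeq\rho_j$, which is excluded. Suppose that $cX_i=X_i^*$. Then $\langle y,cz\rangle$ is a non-degenerate alternating $E$-bilinear form on $X_i$. The period is a symplectic period of a cusp form on $\GL_{n_i/E}$, and it vanishes by \cite{JR}.

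In the remaining case $cX_i=X_i$ for all $i$, so $\overline{\mathcal F}=\mathcal F$. Such flags come from $W$, and by Witt's theorem they form one $H(F)$-orbit. By the Iwasawa decomposition and \eqref{eq:mod}, this orbit contributes $\ell(\widehat f)$.
\end{proof}

\begin{corollary}\label{cor:generic}
A cusp form $\varphi$ on $G$ with $\cP(\varphi)\ne0$ has a non-zero Whittaker function.
\end{corollary}

\begin{proof}
The restriction of $\varphi$ to $[G']$ is rapidly decreasing, together with its derivatives. By Lemma \ref{lem:sobolev} and Proposition \ref{prop:orbits}, it has a non-zero component in $L^2_\chi$ for some linear $\chi$. The parabolic subgroups representing $\chi$ lie in $P$, so $\varphi_N\ne0$. Now apply \eqref{eq:fourier}.
\end{proof}

\subsection{The residual representation}

Let $\cJ\subset L^2_{\chi_\rho}$ be the orthogonal complement of all the $\Theta_f$ with $\widehat f=0$.

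\begin{proposition}\label{prop:J}
\leavevmode
\begin{enumerate}
\item The representation $\cJ$ is irreducible and isomorphic to $J$. It contains all the residues $R(f)$.
\item The pull-back of $\cP|_\cJ$ to $I(1/2)$ is a non-zero multiple of $\ell$.
\item Let $\pr_{J_f}$ be the projection of $L^2([G'])$ onto its $J_f$-isotypic subspace for $G'(\A_f)$. Then $\cP(\pr_{J_f}\xi)=\cP(\pr_\cJ\xi)$ for every smooth vector $\xi$.
\end{enumerate}
\end{proposition}

\begin{proof}
By Lemma \ref{lem:sobolev} and Proposition \ref{prop:orbits}, $\cP$ vanishes on the smooth vectors of the complement of $\cJ$ in $L^2_{\chi_\rho}$. So
\begin{equation}\label{eq:PJ}
\cP(\pr_\cJ\Theta_f)=\ell(\widehat f),
\end{equation}
and in particular $\cJ\ne0$. The vector $\pr_\cJ\Theta_f$ depends only on $\widehat f$. Thus the $K$-finite vectors of $\cJ$ form a unitary quotient of a finite sum of copies of $I(1/2)$. So $\cJ$ is a finite sum of copies of $J$, and its $K$-finite vectors are automorphic forms.

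By the definition of $\cJ$, these are exactly the square-integrable automorphic forms whose cuspidal components are as in Lemma \ref{lem:residue}. In particular $R(f)\in\cJ$.

Taking the cuspidal component for $(Q,\rho_1\otimes\dots\otimes\rho_k)$ gives a map $\cJ\to I(-1/2)$. We claim that it is injective. Let $\xi$ be in its kernel. After a twist, the constant term $\xi_P$ is an automorphic form on $\GL_n(\A_E)$ with cuspidal support $\{\rho_i\}$. By \cite{Fr,FS}, it is a sum of derivatives of Eisenstein series at that unitary point. The intertwining operators are holomorphic and invertible there, so series for the given ordering suffice. Since the $\rho_i$ are distinct, the component of such a series for the given ordering is its own section. Hence $\xi_P=0$. So all cuspidal components of $\xi$ vanish, and $\xi=0$.

Since $\Hom(J,I(-1/2))$ is a line, we obtain (1). Then (2) follows from \eqref{eq:PJ}.

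For (3), note that $\pr_{J_f}$ preserves each $L^2_\chi$. Its image lies in the discrete spectrum, because prescribed Satake parameters cut out a null set in each continuous family. Suppose that $\chi$ is linear and that $J_f$ occurs in $L^2_\chi$. Comparing Satake parameters by the theorem of Jacquet and Shalika \cite{JS} gives $\chi=\chi_\rho$. The non-linear data contribute nothing to $\cP$, by Proposition \ref{prop:orbits}. Within $L^2_{\chi_\rho}$ only $\cJ$ contributes. Finally, the decomposition by cuspidal data converges in $\mathcal H^r$, so (3) follows from Lemma \ref{lem:sobolev}.
\end{proof}

\section{The cycle class and the conjectures of Hodge and Tate}\label{sec:final}

\subsection{The period of the test vector}

\begin{proposition}\label{prop:key}
There is $\varphi_f\in\pi_f$ with $\cP(u\otimes\varphi_f)\ne0$.
\end{proposition}

\begin{proof}
Since $\pi$ is generic, $\pi_v=\pi^{\lambda_v}$ for $v\mid\infty$. Consider the continuous $G'(\A)$-equivariant map
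\[
\mathcal T:\pi\longrightarrow\cJ,\qquad\varphi\longmapsto\pr_\cJ(\varphi|_{G'}).
\]
It is non-zero by Propositions \ref{prop:RS} and \ref{prop:J}(1). By the uniqueness in Theorem \ref{thm:arch}, it factors as $(\bigotimes_{v\mid\infty}T_v)\otimes\mathcal T_f$. The map $\mathcal T_f:\pi_f\to J_f$ is non-zero, hence surjective.

By Proposition \ref{prop:J}(2) and \eqref{eq:ell}, the functionals $\ell^{\lambda_v}$ and $\ell_f$ factor through $A^{\lambda_v}$ and $J_f$. Up to a non-zero constant,
\[
\cP(\mathcal T(u\otimes\varphi_f))=\ell_f(\mathcal T_f\varphi_f)\prod_{v\mid\infty}\ell^{\lambda_v}(T_vu^{\lambda_v}).
\]
Each archimedean factor is non-zero, by Theorem \ref{thm:arch} and Lemma \ref{lem:ell}. So we can choose $\varphi_f$ that makes this expression non-zero. Put $\xi=(u\otimes\varphi_f)|_{G'}$. By Proposition \ref{prop:J}(3), $\cP(\pr_{J_f}\xi)\ne0$.

The group $G'(\A_f)$ acts unitarily on $\mathcal H^r$, and its isotypic projections there agree with those on $L^2$. So $\pr_{J_f}\xi$ lies in the closure in $\mathcal H^r$ of the span of the $G'(\A_f)$-translates of $\xi$. After averaging, the approximating vectors have a fixed level. By Lemma \ref{lem:sobolev}, $\cP$ is non-zero on some translate of $\xi$. That translate is the restriction of $u\otimes g\varphi_f$ for some $g\in G'(\A_f)$.
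\end{proof}

\subsection{Algebraicity}

\begin{theorem}\label{thm:main}
Let $\pi$ be a tempered, globally generic cuspidal representation of weight $\lambda$ with an interlacing summand, and let $U$ be neat. No non-zero class in $H^d(\pi)^U$ is orthogonal to $\cS(U,M)$. Moreover, there is a cuspidal representation $\pi'\simeq\pi$ such that
\[
\cS(U,M^\vee)\cap H^d(\Sh(U),\cM^\vee)[\pi_f]=H^d(\pi')^U .
\]
\end{theorem}

\begin{proof}
Any non-zero vector generates $\pi_f$. So the first assertion follows from Propositions \ref{prop:pairing} and \ref{prop:key}. It also applies to the complex conjugate $\bar\pi$, which has the interlacing summand $\rho^\vee$.

We may assume that $\pi_f^U\ne0$. By Lemma \ref{lem:cusp}, the generalized eigenspace for the unramified Hecke eigenvalues of $\pi$ lies in cuspidal cohomology, which is a semisimple Hecke module. Hence the projector onto $H^d(\Sh(U),\cM^\vee)[\pi_f]$ is given by an element of the Hecke algebra. So the intersection in the statement is the projection of $\cS(U,M^\vee)$. It is determined by its annihilator in the Poincar\'e dual space
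\[
\bigoplus_{\sigma_\infty}\Hom(\sigma_\infty\otimes\bar\pi_f,L^2_{\rm cusp}([G]))\otimes H^d(\g,K;\sigma_\infty\otimes M)\otimes\bar\pi_f^U .
\]

By Proposition \ref{prop:pairing} and Corollary \ref{cor:generic}, the annihilator contains every summand with non-generic $\sigma_\infty$. By \S\ref{ss:VZ}, only $\sigma_\infty=\bar\pi_\infty$ remains. In its multiplicity space, the embeddings with zero Whittaker functional form a hyperplane, by uniqueness of Whittaker models. The annihilator also contains the part defined by this hyperplane.

The quotient of the dual space by all these subspaces is an irreducible Hecke module. The annihilator is a proper submodule, by the first assertion for $\bar\pi$. So it is exactly the sum of these subspaces. The theorem follows, with $\pi'$ the copy of $\pi$ that is orthogonal to all copies that are not globally generic.
\end{proof}

\subsection{Hodge and Tate classes}

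\begin{corollary}\label{cor:tate}
Under the hypotheses of Corollary \ref{cor:intro}, the following three subspaces of $H^d(\Sh(U),\cM^\vee)[\pi_f]$ coincide:
\begin{enumerate}
\item the classes that are combinations of Siegel cycles;
\item the classes of Hodge type $(d/2,d/2)$;
\item for any isomorphism $\C\simeq\overline\Q_\ell$, the classes in \'etale cohomology twisted by $d/2$ that are fixed by an open subgroup of the Galois group.
\end{enumerate}
\end{corollary}

\begin{proof}
Since $\pi$ is tempered, its Arthur parameter is generic. By \cite[Theorems 2.5.1 and 2.5.2]{Mok}, every discrete automorphic representation with finite part $\pi_f$ is tempered at infinity and has multiplicity one. So only discrete series contribute, each at most once.

The discrete series indexed by $(I_v)$ has Hodge type $(p,q)$ with
\[
|p-q|=2\,\Big|\sum_v\sum_{i\in I_v}a_{v,i}\Big| .
\]
By hypothesis this vanishes only for the generic one. So the second space is $H^d(\pi)^U$. By Theorem \ref{thm:main} and multiplicity one, it equals the first.

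At $v$, the centre $Z'$ acts on $m^{\lambda_v}$ by the exponent $2\sum_i\lambda_{v,2i}=2\sum_ia_{v,2i}=0$. So $m$ and the dual vector $m^\vee$ are fixed by $HZ'$, and they give sections of the \'etale local systems on the canonical model for $HZ'$. Each Siegel cycle is therefore fixed by an open subgroup of the Galois group. Thus the first space is contained in the third.

Finally, Tate classes have Hodge--Tate weight zero. By the Hecke-equivariant comparison theorem of \cite{DLLZ}, the dimension of the third space is at most that of the second.
\end{proof}

\begin{thebibliography}{GeRS}
\small
\bibitem[AG]{AG} A. Aizenbud, D. Gourevitch, \emph{Generalized Harish-Chandra descent, Gelfand pairs, and an Archimedean analog of Jacquet--Rallis's theorem}, Duke Math. J. 149 (2009).
\bibitem[BAS]{BAS} A. Ben-Artzi, D. Soudry, \emph{$L$-functions for $\U_m\times R_{E/F}\GL_n$ $(n\le[m/2])$}, Contemp. Math. 488 (2009).
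\bibitem[BC]{BC} N. Bergeron, L. Clozel, \emph{Spectre automorphe des vari\'et\'es hyperboliques et applications topologiques}, Ast\'erisque 303 (2005).
\bibitem[BMM]{BMM} N. Bergeron, J. Millson, C. M\oe glin, \emph{The Hodge conjecture and arithmetic quotients of complex balls}, Acta Math. 216 (2016).
\bibitem[BR]{BR} D. Blasius, J. Rogawski, \emph{Tate classes and arithmetic quotients of the two-ball}, in The zeta functions of Picard modular surfaces, CRM, 1992.
\bibitem[Bor]{Bor} A. Borel, \emph{Stable real cohomology of arithmetic groups II}, Progr. Math. 14 (1981).
\bibitem[BW]{BW} A. Borel, N. Wallach, \emph{Continuous cohomology, discrete subgroups, and representations of reductive groups}, 2nd ed., AMS, 2000.
\bibitem[Car]{Car} A. Caraiani, \emph{Local-global compatibility and the action of monodromy on nearby cycles}, Duke Math. J. 161 (2012).
\bibitem[CLR]{CLR} A. Cauchi, F. Lemma, J. Rodrigues Jacinto, \emph{Algebraic cycles and functorial lifts from $G_2$ to $\mathrm{PGSp}_6$}, arXiv, 2022.
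\bibitem[DLLZ]{DLLZ} H. Diao, K.-W. Lan, R. Liu, X. Zhu, \emph{Logarithmic Riemann--Hilbert correspondences for rigid varieties}, J. Amer. Math. Soc. 36 (2023).
\bibitem[DP]{DP} S. Dijols, D. Prasad, \emph{Symplectic models for unitary groups}, Trans. Amer. Math. Soc. 372 (2019).
\bibitem[DX]{DX} C.-P. Dong, H. Xue, \emph{On the nonvanishing hypothesis for Rankin--Selberg convolutions for $\GL_n(\C)\times\GL_n(\C)$}, Represent. Theory 21 (2017).
\bibitem[Fl]{Fl} Y. Flicker, \emph{Twisted tensors and Euler products}, Bull. Soc. Math. France 116 (1988).
\bibitem[FZ]{FZ} Y. Flicker, D. Zinoviev, \emph{On poles of twisted tensor $L$-functions}, Proc. Japan Acad. 71 (1995).
\bibitem[Fr]{Fr} J. Franke, \emph{Harmonic analysis in weighted $L_2$-spaces}, Ann. Sci. \'Ec. Norm. Sup\'er. 31 (1998).
\bibitem[FS]{FS} J. Franke, J. Schwermer, \emph{A decomposition of spaces of automorphic forms, and the Eisenstein cohomology of arithmetic groups}, Math. Ann. 311 (1998).
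\bibitem[GeRS]{GeRS} S. Gelbart, J. Rogawski, D. Soudry, \emph{Endoscopy, theta-liftings, and period integrals for the unitary group in three variables}, Ann. of Math. 145 (1997).
\bibitem[GH]{GH} J. Getz, H. Hahn, \emph{Algebraic cycles and Tate classes on Hilbert modular varieties}, arXiv:1507.04422.
\bibitem[GRS]{GRS} D. Ginzburg, S. Rallis, D. Soudry, \emph{The descent map from automorphic representations of $\GL(n)$ to classical groups}, World Scientific, 2011.
\bibitem[HLR]{HLR} G. Harder, R. Langlands, M. Rapoport, \emph{Algebraische Zyklen auf Hilbert-Blumenthal-Fl\"achen}, J. reine angew. Math. 366 (1986).
\bibitem[IP]{IP} A. Ichino, K. Prasanna, \emph{Hodge classes and the Jacquet--Langlands correspondence}, Forum Math. Pi 11 (2023).
\bibitem[JR]{JR} H. Jacquet, S. Rallis, \emph{Symplectic periods}, J. reine angew. Math. 423 (1992).
\bibitem[JS]{JS} H. Jacquet, J. Shalika, \emph{On Euler products and the classification of automorphic forms II}, Amer. J. Math. 103 (1981).
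\bibitem[KK]{KK} H. Kim, M. Krishnamurthy, \emph{Base change lift for odd unitary groups}, in Functional analysis VIII, Aarhus, 2004.
\bibitem[KV]{KV} A. Knapp, D. Vogan, \emph{Cohomological induction and unitary representations}, Princeton, 1995.
\bibitem[LM]{LM} E. Lapid, Z. Mao, \emph{On the asymptotics of Whittaker functions}, Represent. Theory 13 (2009).
\bibitem[LO]{LO} E. Lapid, O. Offen, \emph{On the distinguished spectrum of $\Sp_{2n}$ with respect to $\Sp_n\times\Sp_n$}, Kyoto J. Math. 58 (2018).
\bibitem[LXZ]{LXZ} S. Leslie, J. Xiao, W. Zhang, \emph{Unitary Friedberg--Jacquet periods and their twists}, preprints.
\bibitem[LX]{LX} W. Lu, G. Xi, \emph{Periods detecting Eisenstein series and sums of $L$-values}, preprint.
\bibitem[MW]{MW} C. M\oe glin, J.-L. Waldspurger, \emph{Spectral decomposition and Eisenstein series}, Cambridge, 1995.
\bibitem[Mok]{Mok} C. P. Mok, \emph{Endoscopic classification of representations of quasi-split unitary groups}, Mem. Amer. Math. Soc. 235 (2015).
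\bibitem[NT]{NT} J. Newton, J. Thorne, \emph{Symmetric power functoriality for holomorphic modular forms, II}, Publ. Math. IH\'ES 134 (2021).
\bibitem[Qiu]{Qiu} Y. Qiu, \emph{Tate classes on Siegel 3-folds}, arXiv:2105.03916.
\bibitem[Sou]{Sou} D. Soudry, \emph{On Langlands functoriality from classical groups to $\GL_n$}, Ast\'erisque 298 (2005).
\bibitem[SZ]{SZ} B. Sun, C.-B. Zhu, \emph{Multiplicity one theorems: the Archimedean case}, Ann. of Math. 175 (2012).
\bibitem[Tam]{Tam} B. Tamir, \emph{On $L$-functions and intertwining operators for unitary groups}, Israel J. Math. 73 (1991).
\bibitem[VZ]{VZ} D. Vogan, G. Zuckerman, \emph{Unitary representations with non-zero cohomology}, Compositio Math. 53 (1984).
\bibitem[Wal]{Wal} N. Wallach, \emph{Real reductive groups II}, Academic Press, 1992.
\end{thebibliography}

\end{document}
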